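\documentclass{amsart}
\usepackage{amssymb,amscd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mo}{\mathcal{O}}
\newcommand{\mi}{\mathcal{I}}
\newcommand{\mj}{\mathcal{J}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gr}{\mathrm{Gr}}

\begin{document}
\title[Hodge type of slc Fano log pairs]{Hodge type of Fano log pairs with semi-log canonical singularities}
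\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J45; Secondary 14C30, 14E30, 14F17}
\keywords{Hodge type, Fano varieties, semi-log canonical singularities, Ax--Katz theorem}

\begin{abstract}
Let $(X,\Delta)$ be an $n$-dimensional Fano log pair with semi-log canonical singularities such that $-(K_X+\Delta)-rH$ is nef for a very ample divisor $H$. We show that the cohomology of $X$ agrees with that of projective space in all Hodge degrees $p<r/(n+2-r)$. This bound is sharp. It extends the theorems of Deligne and of Esnault, Nori and Srinivas from varieties defined by few equations to Fano varieties of any codimension. As consequences we obtain higher rational connectivity, and congruences of Ax--Katz type for the number of rational points.
\end{abstract}
\maketitle

\section*{Introduction}
A Fano variety resembles projective space in two basic ways: its fundamental group is trivial, and $H^q(X,\mo_X)=0$ for $q>0$. Both facts survive very general singularities. Simple connectedness was proved by Fujino and Liu \cite{FL17} for unions of strata of semi-log canonical (slc) Fano log pairs, and later by Fujino \cite{Fuj22} for quasi-log canonical pairs. It is natural to ask how far the resemblance goes, and to expect that the answer depends on the index.

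For varieties defined by few equations there is a classical answer. Let $h$ be the hyperplane class and $F$ the Hodge filtration. We say that a closed subset $Z\subset\PP^M$ has \emph{Hodge type at least $\kappa$} if, for $0\le p<\kappa$ and all $k$,
\[
\Gr_F^pH^k(Z,\C)=\begin{cases}\C\cdot h^p\neq0&\text{if }k=2p,\\0&\text{otherwise}\end{cases}
\]
(cf.~\cite[Section 2]{BE02}). If $Z$ is defined by equations of degrees $d_1,\dots,d_m$, then its Hodge type is at least $\lceil (M+1-\sum d_i)/\max d_i\rceil$. This is due to Deligne \cite{Del73} for smooth complete intersections, to Deligne and Dimca \cite{DD90} for singular hypersurfaces, and to Esnault, Nori and Srinivas \cite{ENS92} in general. It is the Hodge-theoretic counterpart of the congruences of Ax \cite{Ax64} and Katz \cite{Kat71}.

The bound is positive exactly when $\sum d_i\le M$, which for a complete intersection is the Fano condition. So Kodaira vanishing and Esnault's congruence \cite{Esn03} are intrinsic forms of the case $\kappa=1$. We prove an intrinsic form for every $\kappa$.

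\begin{thm}\label{thm: main}
Let $X\subset\PP^M$ be connected of positive dimension, with hyperplane divisor $H$. Let $(X,\Delta)$ be a log pair with slc singularities such that $-(K_X+\Delta)-rH$ is nef for some real number $r>0$. Let $W$ be a non-empty union of slc strata, for example $W=X$, and put $n=\dim W$. Then $r\le n+1$, and $W$ has Hodge type at least
\[
\kappa=\left\lceil\frac{r}{n+2-r}\right\rceil .
\]
\end{thm}

This is Deligne's bound for a hypersurface of the same dimension and index, so it is sharp (Remark~\ref{rmk: sharp}). It does not involve the codimension, the degree or the equations of $X$, and $X$ need not be a local complete intersection. For a Fano manifold it says that $h^{p,q}(X)=\delta_{pq}$ for all $q$ and all $p<r/(n+2-r)$; to our knowledge this case is already new. The first step beyond Kodaira vanishing occurs for $r>n/2+1$, the range in which Wi\'sniewski \cite{Wis90} proved $h^{1,1}=1$.

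We obtain Theorem~\ref{thm: main} as the case $m=0$ of the next statement. For $X=\PP^n$ and $r=n+1$ it is the theorem of \cite{ENS92}.

\begin{thm}\label{thm: eq}
In the situation of Theorem~\ref{thm: main}, put $d_0=n+2-r$. Let $f_1,\dots,f_m$ be any homogeneous polynomials of degrees $d_1,\dots,d_m\ge1$, and put
\[
\sigma=\sum_{i=1}^m d_i,\qquad \tau=\sigma-m,\qquad e=\max\{1,d_1,\dots,d_m\},\qquad d=\min\{d_0+\tau,\ d_0e\}.
\]
Then $Z=W\cap\{f_1=\dots=f_m=0\}$ has Hodge type at least $\lceil (r-\sigma)/d\rceil$.
\end{thm}

\noindent Together with \cite{FL17}, Theorem~\ref{thm: main} shows that the rational connectivity of $W\to\C\PP^\infty$ grows linearly in $n$ when $n-r$ is fixed:

\begin{cor}\label{cor: top}
In Theorem~\ref{thm: main}, the maps $H^k(\C\PP^\infty,\Q)\to H^k(W,\Q)$ for $k<2\kappa$ and $\pi_i(W)\otimes\Q\to\pi_i(\C\PP^\infty)\otimes\Q$ for $2\le i\le2\kappa-2$ are isomorphisms.
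\end{cor}

\begin{cor}\label{cor: count}
In Theorem~\ref{thm: eq}, assume that $\kappa=\lceil(r-\sigma)/d\rceil$ is positive and that $Z\subset \PP^M$ is defined over a number field $K$. Then for all but finitely many primes $\mathfrak p$ of $K$, and every finite extension $\mathbb F_q$ of the residue field at $\mathfrak p$, the reduction of $Z$ satisfies
\[
\#Z(\mathbb F_q)\equiv1+q+\dots+q^{\kappa-1}\pmod{q^\kappa}.
\]
\end{cor}

Vanishing theorems for differential forms are not available in this generality, so we replace $j$-forms by functions near the diagonal in the product of $j+1$ copies of the affine cone. The projectivization of this product is the ruled join. It is again Fano, of index $(j+1)r$, while the diagonal has codimension $j(n+1)$. The difference pays for a thickening of the diagonal that has no non-constant cohomology and still detects $j$-forms. The main new ingredient is Lemma~\ref{lem: face}, which shows that these thickenings form a complex even when $X$ is singular.

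Several of the tools are borrowed. The complex is a truncated form of the \v Cech--Alexander complex \cite{Gro68}. Passing from the product to the join is Deligne's device (see \cite{FuL81}). Applying vanishing theorems to powers of an ideal follows \cite{BEL91}, and the induction over strata follows \cite{FL17}.

We prove nothing about torsion, and we do not expect the range in Corollary~\ref{cor: top} to be optimal. For manifolds of very large index, the secant defect found in \cite{HK05} and the Barth--Larsen theorem give a longer range, although they say nothing about the middle cohomology.

\medskip

\noindent{\bf Conventions:} The ground field is $\C$, and our notation for pairs is that of \cite{Kol13}. Valuations are divisorial, and $A(v)$ is the log discrepancy with respect to the pair under discussion. Cohomology without coefficients is singular cohomology with coefficients in $\C$, carrying the mixed Hodge structure of \cite{Del74}.

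\section{Preliminary}
An \emph{lc stratum} of a normal log canonical (lc) pair is an lc center or a connected component. Let $(X,\Delta)$ have slc singularities, and let $\nu\colon(\bar X,\bar\Delta)\to X$ be the normalization, with $K_{\bar X}+\bar\Delta=\nu^*(K_X+\Delta)$. An \emph{slc stratum} is the image of an lc stratum of $(\bar X,\bar\Delta)$. We use the following facts for $X$ projective (see \cite{Fuj14} and \cite[Section 1]{FL17}):
\begin{enumerate}
\item[(a)] intersections of slc strata are unions of slc strata;
\item[(b)] if $W$ is an slc stratum and $E$ is the union of the slc strata strictly contained in $W$, then $W\setminus E$ is normal;
\item[(c)] if $X$ is connected and $-(K_X+\Delta)$ is ample, then one slc stratum $W_0$ is contained in all the others.
\end{enumerate}

\begin{lem}\label{lem: strata}
Let $W$ and $E$ be as in {\rm(b)}, and let $G$ be an lc stratum of $(\bar X,\bar\Delta)$ with $\nu(G)=W$. Then $G\cap\nu^{-1}(E)$ is a union of lc centers.
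\end{lem}

\begin{proof}
For a point $x$ of an lc pair, let $s(x)$ be the dimension of the smallest lc stratum through $x$. Let $D$ be the normalization of the conductor divisor of $\bar X$, equipped with its different. By \cite[Corollary 4.42]{Kol13}, applied to a dlt model, the finite map $D\to\bar X$ sends lc strata to lc centers. By the same result, if an lc center lies in the image of a component of $D$, then its preimage in that component is a union of lc strata. Hence $D\to\bar X$ preserves $s$.

The gluing involution of $D$ preserves the different, and the fibers of $\nu$ are the classes of the equivalence relation that it generates (\cite[Propositions 5.3 and 5.12]{Kol13}). So $s$ is constant on the fibers of $\nu$.

Now let $x\in G\cap\nu^{-1}(E)$. Some point over $\nu(x)$ lies on an lc center of dimension less than $\dim W$, so $s(x)<\dim G$. The smallest lc stratum through $x$ is therefore strictly contained in $G$, and it maps into $E$.
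\end{proof}

\begin{defn}[cf.~\cite{FST11}]\label{def: ideal}
Let $(J,\Theta)$ be a normal irreducible lc pair, $\fa\subset\mo_J$ a non-zero ideal and $\lambda\ge0$ a rational number. We put
\[
\mj(\fa^\lambda)=\{g\in\mo_J\mid A(v)+v(g)\ge\lambda\,v(\fa)\text{ for all }v\}.
\]
\end{defn}

The condition can be tested on one log resolution of $(J,\Theta,\fa)$. So $\mj(\fa^\lambda)$ is a coherent ideal, and its formation commutes with smooth pullback. It decreases with $\lambda$, it equals $\mo_J$ outside the zero set $V(\fa)$, and $\fa\cdot\mj(\fa^\lambda)\subset\mj(\fa^{\lambda+1})$.

\begin{lem}\label{lem: van}
Assume moreover that $J$ is projective, that $\mo_J(1)$ is ample, that $K_J+\Theta\sim_\Q-\rho\,\mo_J(1)$, and that $\fa(1)$ is globally generated. Let $T$ be a finite, possibly empty, union of centers of valuations $v$ with $A(v)=\lambda v(\fa)$. Then
\[
H^i\bigl(J,(\mj(\fa^\lambda)\cap\mi_T)(t)\bigr)=0\qquad\text{for }i>0\text{ and }t>\lambda-\rho.
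\]
\end{lem}

\begin{proof}
Take a log resolution $\pi\colon J'\to J$ on which the chosen valuations appear as divisors. Write $\fa\mo_{J'}=\mo_{J'}(-R)$ and
\[
K_{J'}+\sum b_PP=\pi^*(K_J+\Theta)+\lambda R .
\]
The chosen divisors have $b_P=1$, and for them we put $l_P=1$. For the other divisors we put $l_P=\lceil b_P\rceil-1$ if $b_P>0$, and $l_P=\lfloor b_P\rfloor$ if $b_P\le0$. Let $L=-\sum l_PP$. Since $l_P<0$ only for exceptional $P$, we have $\pi_*\mo_{J'}(L)=\mj(\fa^\lambda)\cap\mi_T$. The divisor $B'=\sum(b_P-l_P)P$ has coefficients in $[0,1]$. With $\xi=\pi^*\mo_J(1)$,
\[
L+t\xi-(K_{J'}+B')\sim_\Q(t+\rho-\lambda)\xi+\lambda(\xi-R).
\]
As $\xi-R$ is free, the last term can be absorbed into $B'$, which remains a simple normal crossing boundary. What is left is the pullback of an ample divisor. The higher cohomology of $\pi_*\mo_{J'}(L+t\xi)$ then vanishes by the theorem of Ambro and Fujino \cite[Theorem 6.3]{Fuj11}.
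\end{proof}

\section{Proof}
Until the end of Proposition~\ref{prop: key}, $(V,B)$ is a normal irreducible projective lc pair of positive dimension, with $B$ a $\Q$-divisor. We are given a finite morphism $\nu\colon V\to\PP^M$ and a rational number $r>0$ such that
\[
K_V+B\sim_\Q-rH,\qquad H=\nu^*\mo(1).
\]

\begin{lem}\label{lem: point}
Every lc stratum of $(V,B)$ has dimension at least $r-1$. If $\fm_x\subset\mo_V$ is the inverse image of the ideal of a point $x\in\PP^M$, then $A(v)\ge(r-1)v(\fm_x)$ for all $v$.
\end{lem}

\begin{proof}
Let $G$ be an lc stratum. By Lemma~\ref{lem: van} with $\lambda=0$, the sheaf $\mo_G(t)$ has no cohomology for $-r<t<0$. So the Hilbert polynomial of $G$ has at least $r-1$ roots.

If the second claim fails, the log canonical threshold $\mu$ of $\fm_x$ satisfies $0\le\mu<r-1$. It is computed by a valuation whose center is a point $T$, and $\mj(\fm_x^\mu)=\mo_V$. Lemma~\ref{lem: van} gives $H^1(V,\mi_T(-1))=0$. Then $0=H^0(V,\mo_V(-1))$ surjects onto $\C$, which is absurd.
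\end{proof}

Let $C=\operatorname{Spec}\bigoplus_{t\ge0}H^0(V,tH)$, and let $x=(x_0,\dots,x_M)\colon C\to\mathbb A^{M+1}$ be the finite map induced by $\nu$. The complement $Y$ of the vertex is a $\Gm$-bundle over $V$. For any variety $S$ over $\PP^M$, we denote by $\hat S$ the pullback of the $\Gm$-bundle $\mathbb A^{M+1}\setminus\{0\}$; thus $Y=\hat V$. With the boundary induced by $B$, the cone $C$ is lc, because $r>0$ (\cite[Lemma 3.1]{Kol13}).

For $j\ge0$ consider the join and its open subset
\[
J_j=(C^{j+1}\setminus\{0\})/\Gm\ \supset\ J_j^\circ=Y^{j+1}/\Gm .
\]
We write points of $C^{j+1}$ as $(y_0,\dots,y_j)$. The variety $J_j$ is normal and projective, and the local sections of the ample line bundle $\mo(1)$ are the homogeneous functions of degree one. The product boundary on $C^{j+1}$ is lc and descends to an lc boundary $\Theta_j$. The complement of $J_j^\circ$ has codimension at least two. Moreover $J_j^\circ$ is a torus bundle over $V^{j+1}$, on which each copy of $H$ pulls back to $\mo(1)$. Hence
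\[
K_{J_j}+\Theta_j\sim_\Q-(j+1)r\,\mo(1).
\]

Let $\fa_j$ be the ideal generated by the sections $x_l(y_a)-x_l(y_b)$ of $\mo(1)$. Its zero set lies in $J_j^\circ$, and $x(y_0)$ defines a finite map $\rho_j\colon V(\fa_j)\to\PP^M$. For $j\ge1$ put $\mj_j(\lambda)=\mj(\fa_j^\lambda)$. On $J_0=V$, where $\fa_0=0$, put $\mj_0(0)=\mo$ and $\mj_0(\lambda)=0$ for $\lambda>0$.

\begin{lem}\label{lem: face}
Let $q\colon J_{j+1}^\circ\to J_j^\circ$ be a projection omitting one factor. Then
\[
q^*\mj_j(\lambda)\subset\mj_{j+1}(\lambda+r).
\]
In particular $\mj_j(jr)=\mo$ for all $j$.
\end{lem}

\begin{proof}
Let $z\in\mathbb A^{M+1}\setminus\{0\}$ lie over $\bar z\in\PP^M$, and let $\fm_z\subset\mo_Y$ be the inverse image of its ideal. Locally $Y=V\times\Gm$, with $\fm_z=\fm_{\bar z}+(t-1)$ for the coordinate $t$ of $\Gm$. By Lemma~\ref{lem: point}, and since products of lc pairs are lc, every valuation over $Y$ satisfies
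\begin{equation}\label{eq: lct}
A(v)\ge\max\{r-1,0\}\,v(\fm_{\bar z})+v(t-1)\ge r\,v(\fm_z).
\end{equation}

To prove the lemma we may work on $Y^{j+1}\times Y\to Y^{j+1}$. Let $g$ be a non-zero local section of $\mj_j(\lambda)$. Let $Q$ be a log resolution of the boundary, the ideal $\fa_j$ and $g$, over the domain of $g$; for $j=0$ we have $\lambda=0$ and ignore the ideal. Write $\fa_j\mo_Q=\mo_Q(-R)$. The crepant boundary on $Q$ plus $\lambda R-\operatorname{div}(g)$ has coefficients at most one. It is therefore bounded above by a reduced simple normal crossing divisor $\Sigma$.

Let $B_Y$ be the boundary of $Y$, and let $A'$ denote log discrepancies for the pair $(Q\times Y,\ \Sigma\times Y+Q\times B_Y)$. Then
\[
A(v)+v(g)-\lambda v(\fa_j)\ge A'(v).
\]
Let $\fb$ be the ideal on $Q\times Y$ generated by the $x_l(y)-x_l(y_0)$, where $y$ is the last factor. We claim that $A'(v)\ge r\,v(\fb)$.

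Fix $w\in Q$. The restriction of $\fb$ to $\{w\}\times Y$ is an ideal $\fm_z$. Choose an integer $N>r$ and divisors $D_1,\dots,D_N$ defined by general linear combinations of the generators of $\fb$. By \eqref{eq: lct}, the restriction of $B_Y+\frac rN\sum D_i$ to $\{w\}\times Y$ is lc. Choose local coordinates at $w$ whose hyperplanes contain the components of $\Sigma$. Applying inversion of adjunction \cite{Kaw07} to these hyperplanes one at a time, we see that
\[
\Bigl(Q\times Y,\ \Sigma\times Y+Q\times B_Y+\tfrac rN\sum D_i\Bigr)
\]
is lc near $\{w\}\times Y$. Since $v(D_i)\ge v(\fb)$ and $w$ is arbitrary, the claim follows.

Both $\fa_j$ and $\fb$ are contained in $\fa_{j+1}$. Hence $A(v)+v(g)\ge(\lambda+r)v(\fa_{j+1})$, as required. The last assertion follows by induction from $1\in\mj_0(0)$.
\end{proof}

For a non-empty union $G$ of lc strata of $(V,B)$, let $\mi_{G,j}$ be the ideal of the closure of $\hat G^{j+1}/\Gm$ in $J_j$.

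\begin{lem}\label{lem: acyclic}
Let $\lambda>0$, and let $t$ be an integer with $\lambda-(j+1)r<t\le0$. Put $\mathcal Q=\mo/(\mj_j(\lambda)+\mi_{G,j})$. If $t<0$, then $\mathcal Q(t)$ has no cohomology. If $t=0$ and $\mj_j(\lambda)\ne\mo$, then the cohomology of $\mathcal Q$ is $\C\cdot1$ in degree zero.
\end{lem}

\begin{proof}
If $G=V$, then $\mi_{G,j}=0$. Otherwise $\mi_{G,j}$ defines a union of lc centers of $(J_j,\Theta_j)$. For $j\ge1$ none of them lies in $V(\fa_j)$, because one factor can be rescaled. So their lc places satisfy $A(v)=0=\lambda v(\fa_j)$. Consider
\[
0\to\mj_j(\lambda)\cap\mi_{G,j}\to\mj_j(\lambda)\oplus\mi_{G,j}\to\mo\to\mathcal Q\to0 .
\]
After twisting by $t$, the first three terms have no higher cohomology, by Lemma~\ref{lem: van} applied with the exponents $\lambda$ and $0$. They have no sections if $t<0$, and a proper ideal has no sections if $t=0$.
\end{proof}

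We now come to the main step. Let $f_i,\sigma,\tau,e$ be as in Theorem~\ref{thm: eq}. Let $G$ be an lc stratum of $(V,B)$, and let $G'\subsetneq G$ be a union of lc centers, possibly empty. Let $n\ge\dim G$ be an integer, and define $d_0$ and $d$ as in Theorem~\ref{thm: eq}. By Lemma~\ref{lem: point} we have $d_0\ge1$. Denote the common zero sets of the $f_i$ on $G$, $G'$, $\nu(G)$, $\nu(G')$ by $U$, $U'$, $Z$, $Z'$ respectively.

\begin{prop}\label{prop: key}
Let $p\ge0$ be an integer with $pd<r-\sigma$. The pullback map
\[
H^k(Z,Z')\to H^k(\hat U,\hat U')/F^{p+1}
\]
is zero if $G'\ne\emptyset$ or $k>0$. If $G'=\emptyset$ and $k=0$, its image consists of constants.
\end{prop}

\begin{proof}
The inequality $pd<r-\sigma$ allows us to choose a rational number $u$ with
\begin{equation}\label{eq: u}
u>pd_0,\qquad u+\sigma+\min\{p\tau,\ u(e-1)\}<r .
\end{equation}
Put $\lambda_j=jr+u$ for $0\le j\le p$.

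\smallskip
\emph{Step 1: a complex with only constant cohomology.}
Let $K_j$ be the Koszul complex on $J_j$ of the sections $f_i(y_a)$. It is the exterior algebra on $\bigoplus_{i,a}\mo(-d_i)\,\xi_{ia}$, where $1\le i\le m$ and $0\le a\le j$, with differential $\partial\xi_{ia}=f_i(y_a)$. (If $m=0$, it is just $\mo$.) Let $\fd_j\subset K_j$ be the ideal generated by the differences $\xi_{ia}-\xi_{ib}$, and put
\[
N_j=\sum_{\ell=0}^{jm}\mj_j(\lambda_j-\ell)\,\fd_j^{\,\ell},\qquad K_j(G)=K_j/(N_j+\mi_{G,j}K_j).
\]
The exponents are positive, since $m\le\sigma<r$. As $f_i(y_a)-f_i(y_b)$ lies in $\fa_j(d_i)$, the differential preserves $N_j$. So $K_j(G)$ is a complex, and its terms are supported on $V(\fa_j)$.

Use the generators $\xi_{i0}$ and $\eta_{ia}=\xi_{ia}-\xi_{i0}$ for $a\ge1$. Then $K_j(G)$ is a direct sum indexed by the monomials in them. A monomial of degree $s$ with $\ell$ factors $\eta_{ia}$ contributes
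\[
\bigl(\mo/(\mj_j(\lambda_j-\ell)+\mi_{G,j})\bigr)(-s),\qquad\text{where }s\le\sigma+\ell+\min\{j\tau,\ \ell(e-1)\}.
\]
If $\ell\ge u$, this sheaf is zero, because $\mj_j(jr)=\mo$. If $\ell<u$, then \eqref{eq: u} gives
\[
(\lambda_j-\ell)-(j+1)r=u-\ell-r<-s,
\]
so Lemma~\ref{lem: acyclic} applies. Only the monomial $1$ has $s=0$, and we shall see in Step 2 that $\mj_j(\lambda_j)\ne\mo$. Thus the hypercohomology of $K_j(G)$ is $\C\cdot1$ in degree zero.

The projections $q_0,\dots,q_{j+1}\colon J_{j+1}^\circ\to J_j^\circ$ induce maps of Koszul complexes. They send $\fd_j$ into $\fd_{j+1}$ and $\mi_{G,j}$ into $\mi_{G,j+1}$. By Lemma~\ref{lem: face} they also send $N_j$ into $N_{j+1}$. From now on we use analytic sheaves, which by GAGA does not change the cohomology. Put $\delta=\sum(-1)^aq_a^*$, and let $\mc(G)$ be the total complex of
\[
\rho_{0*}K_0(G)\xrightarrow{\delta}\rho_{1*}K_1(G)\xrightarrow{\delta}\cdots\xrightarrow{\delta}\rho_{p*}K_p(G).
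\]
This is a complex of sheaves of $\C$-vector spaces on $\PP^M$, and it receives a map from the constant sheaf $\C$. It is exact outside $Z$, because a Koszul complex is contractible where one of its sections is a unit. The constant functions form a complex $\Lambda=(\C\to\dots\to\C)$ in degrees $0,\dots,p$, and we have shown that
\begin{equation}\label{eq: const}
\Lambda\to R\Gamma(\PP^M,\mc(G))=R\Gamma(Z,\mc(G)|_Z)
\end{equation}
is a quasi-isomorphism. The same holds for $G'$ if it is non-empty.

\smallskip
\emph{Step 2: from functions to forms.}
On any variety $S$, the rule
\[
\omega_j(g_0\otimes\dots\otimes g_j)=g_0\,dg_1\wedge\dots\wedge dg_j
\]
sends functions near the diagonal of $S^{j+1}$ to K\"ahler $j$-forms on $S$. It kills the $(j+1)$-st power of the ideal of the diagonal, so it is also defined for holomorphic functions. It commutes with pullback, and $\omega_{j+1}\delta=d\,\omega_j$.

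We claim that, for $j\le p$ and $g\in\mj_j(\lambda_j)$, the restriction of $g$ to $\hat G^{j+1}$ vanishes to order greater than $j$ at the generic point of the diagonal. This is clear for $j=0$. For $j\ge1$, take a log resolution $\tilde Y\to Y$. Let $S=\tilde Y$ if $G=V$. Otherwise choose $\tilde Y$ so that it contains a prime divisor $S$ of log discrepancy zero with center $\hat G$.

Near a general point of $S$, the map $S\to\hat G$ is a smooth morphism of smooth varieties, and the crepant boundary is $0$ in the first case and $S$ in the second. There the preimage $\Gamma\subset S^{j+1}$ of the diagonal is smooth of codimension $j\dim\hat G$. Let $v$ be the order of vanishing along $\Gamma$ in $\tilde Y^{j+1}$. Then $A(v)=j\dim\hat G\le j(n+1)$ and $v(\fa_j)\ge1$. Hence
\[
v(g)\ge\lambda_j-j(n+1)=j+u-jd_0>j .
\]
Restricting to $S^{j+1}$ proves the claim. In particular $\mj_j(\lambda_j)\ne\mo$.

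Thus $\omega_j(g)$ is a torsion form on $\hat G$. Such a form pulls back to zero on every smooth variety mapping to $\hat G$. Indeed, it vanishes on a resolution of $\hat G$, and the map lifts to this resolution after a dominant base change. The same holds for analytic sections of $\mj_j(\lambda_j)$, since $\omega_j$ factors through a finite order neighborhood of the diagonal and is linear over functions of $y_0$.

Now let $T$ be a smooth projective variety with a morphism to $U$. Let $\ma_T^\bullet$ be the complex of sheaves on $T$ of $\Gm$-invariant holomorphic forms on $\hat T$, and let $\ma_T^{\le p}$ be its quotient in degrees at most $p$. On $K_j$ define a map that kills every monomial other than $1$, and sends a function $g$ to $\omega_j$ of its pullback to $\hat T^{j+1}$. It kills $\mi_{G,j}$ and the image of $\partial$, because $T$ maps to $U$. It kills $\mj_j(\lambda_j)$ by the preceding paragraph. We obtain a morphism from $\mc(G)|_Z$ to the direct image of $\ma_T^{\le p}$, functorial in $T$. If $G'\ne\emptyset$ and $T$ maps to $U'$, it factors through $\mc(G')|_{Z'}$.

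\smallskip
\emph{Step 3: Hodge theory.}
Compactify $\hat T$ to a $\PP^1$-bundle over $T$. The sheaf of logarithmic $j$-forms on it is the pullback of $\ma_T^j$. So $\ma_T^\bullet$, with its stupid filtration, computes $H^*(\hat T)$ with its Hodge filtration.

Choose compatible proper hypercoverings $T_\bullet\to U$ and $T'_\bullet\to U'$ by smooth projective varieties (\cite[6.2.8]{Del74}). Step 2 gives a commutative diagram
\[
\begin{CD}
R\Gamma(Z,\C)@>>>R\Gamma(Z,\mc(G)|_Z)@>>>R\Gamma(T_\bullet,\ma^{\le p})\\
@VVV@VVV@VVV\\
R\Gamma(Z',\C)@>>>R\Gamma(Z',\mc(G')|_{Z'})@>>>R\Gamma(T'_\bullet,\ma^{\le p}).
\end{CD}
\]
Its arrows come from morphisms of complexes of sheaves, so we may pass to the mapping fibers of the columns. By \cite[8.1.15 and 8.3.8]{Del74}, the fiber of the right column has cohomology $H^k(\hat U,\hat U')/F^{p+1}$. The composite from the left column is the map in the statement.

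If $G'\ne\emptyset$, the middle vertical arrow is a quasi-isomorphism by \eqref{eq: const}, and the composite is zero. If $G'=\emptyset$, omit the lower row. Every class of the middle term then comes from $\Lambda$. Since $\omega_0(1)=1$ and $\omega_j(1)=0$ for $j>0$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: main} and \ref{thm: eq}]
Let $r'<r$ be a positive rational number and $V$ a component of $\bar X$. The divisor $-(K_V+\bar\Delta|_V)-r'H$ is ample. Perturb $\bar\Delta|_V$ to a $\Q$-divisor with the same lc centers, and add a general ample $\Q$-divisor with small coefficients. This gives an lc pair $(V,B)$ with the same lc strata and $K_V+B\sim_\Q-r'H$. By Lemma~\ref{lem: point}, and letting $r'$ tend to $r$, every slc stratum has dimension at least $r-1$. In particular $r\le n+1$.

Fix an integer $p\ge0$ with $pd<r-\sigma$. This inequality is open in $r$, so we may replace $r$ by $r'$. For a closed subset $S\subset\PP^M$, write $S_f=S\cap\{f_1=\dots=f_m=0\}$.

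Let $W_i\subset W$ be an slc stratum, and let $E_i$ be the union of the slc strata strictly contained in it. Choose an lc stratum $G$, in a component $V$ of $\bar X$, with image $W_i$. Put $G'=G\cap\nu^{-1}(E_i)$. By Lemma~\ref{lem: strata} we can apply Proposition~\ref{prop: key}. Write $Z_i=(W_i)_f$ and $Z_i'=(E_i)_f$ for the sets called $Z$ and $Z'$ there.

The map $G\setminus G'\to W_i\setminus E_i$ is finite and surjective, and its target is normal by (b). The trace therefore makes the constant sheaf $\Q$ of the target a direct summand of the direct image of $\Q$. This splitting survives base change and extension by zero, so
\[
H^k(\hat Z_i,\hat Z_i')\to H^k(\hat U,\hat U')
\]
is injective. By strictness it remains injective modulo $F^{p+1}$. Hence, if $E_i\ne\emptyset$ or $k>0$, the second map in the Gysin sequence of mixed Hodge structures
\[
H^{k-2}(Z_i,Z_i')(-1)\xrightarrow{\ h\ }H^k(Z_i,Z_i')\to H^k(\hat Z_i,\hat Z_i')
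\]
has image in $F^{p+1}$. In these cases we get
\begin{equation}\label{eq: gysin}
\Gr_F^aH^k(Z_i,Z_i')=h\cdot\Gr_F^{a-1}H^{k-2}(Z_i,Z_i')\qquad\text{for }a\le p .
\end{equation}

If $E_i\ne\emptyset$, induction on $a$ shows that $\Gr_F^aH^k(Z_i,Z_i')=0$ for all $k$ and all $a\le p$.

If $E_i=\emptyset$, then $W_i$ is the stratum $W_0$ of (c). The last assertion of Proposition~\ref{prop: key} and the injectivity above show that $H^0(Z_0)$ consists of constants. By \eqref{eq: gysin}, for $a\le p$ the space $\Gr_F^aH^k(Z_0)$ is spanned by $h^a$ if $k=2a$, and is zero otherwise. Since $\dim W_0-m\ge r-1-\sigma>p-1$, the set $Z_0$ is non-empty of dimension at least $p$. So these classes $h^a$ are non-zero.

Finally, list the strata contained in $W$ as $W_0,W_1,\dots$ in order of increasing dimension, and put $S_i=W_0\cup\dots\cup W_i$. By (a) we have $W_i\cap S_{i-1}=E_i$, and this set is non-empty for $i\ge1$. Excision gives
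\[
H^k\bigl((S_i)_f,(S_{i-1})_f\bigr)=H^k(Z_i,Z_i').
\]
So the restriction from $W_f$ to $Z_0$ is an isomorphism on $\Gr_F^aH^k$ for all $k$ and all $a\le p$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: top}]
Since $W$ is projective, every Hodge type $(a,b)$ occurring in $H^k(W)$ satisfies $a+b\le k$. If $k<2\kappa$, then $\min\{a,b\}<\kappa$. Hodge symmetry and Theorem~\ref{thm: main} give the assertion on cohomology. By \cite[Theorem 2.7]{FL17}, $W$ is simply connected. The assertion on homotopy groups then follows from the rational Whitehead theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: count}]
By resolution of singularities, $[Z]=\sum c_i[T_i]$ in the Grothendieck ring of $K$-varieties, with $T_i$ smooth and projective. For almost all $\mathfrak p$ the $T_i$ have good reduction, and $\#Z(\mathbb F_q)=\sum c_i\#T_i(\mathbb F_q)$. Let $\ell$ be the residue characteristic, and let $L/K_{\mathfrak p}$ be the unramified extension with residue field $\mathbb F_q$. Consider the virtual Galois representation
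\[
\sum_{i,k}(-1)^kc_i\,[H^k(T_{i,\bar L},\Q_\ell)]-\sum_{a<\kappa}[\Q_\ell(-a)]=\sum_k(-1)^k[P^k],
\]
where $a\ge0$, and $P^k$ is $H^k(Z_{\bar L},\Q_\ell)$ modulo the classes $h^a$ with $a<\kappa$.

Take a simple constituent with non-zero multiplicity. The left side shows that it is crystalline. The right side shows that its Hodge filtration jumps only in degrees at least $\kappa$, by Theorem~\ref{thm: eq} and the de Rham comparison theorem for arbitrary varieties \cite{Bei12}. By weak admissibility, the eigenvalues of the $q$-power Frobenius on its crystalline module are divisible by $q^\kappa$. The Lefschetz trace formula in crystalline cohomology now gives the congruence.
\end{proof}

\begin{rmk}\label{rmk: sharp}
Let $X\subset\PP^{n+1}$ be a smooth Fano hypersurface of degree $d\ge3$, so that $r=n+2-d$ and $\kappa=\lceil r/d\rceil$. The primitive part of $H^{\kappa,n-\kappa}(X)$ has the dimension of the part of the Jacobian ring of degree $\kappa d-r$. This degree lies between $0$ and $d-1$, so the space is non-zero, and Theorem~\ref{thm: main} is sharp. The Segre variety $\PP^a\times\PP^a$ is another boundary case: it has $r/(n+2-r)=1$ and $h^{1,1}=2$.

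Very ampleness cannot be weakened to base point freeness without changing the bound. The double cover of $\PP^5$ branched along a smooth quartic has $r=4$ and $r/(n+2-r)=4/3$, but $h^{1,4}=1$.
\end{rmk}

\end{document}
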